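\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Maj}{\mathfrak{M}}
\newcommand{\mi}{\mathfrak{m}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\abf}{\mathbf{a}}
\newcommand{\bbf}{\mathbf{b}}
\newcommand{\cbf}{\mathbf{c}}
\newcommand{\gbf}{\mathbf{g}}
\newcommand{\tbf}{\mathbf{t}}
\newcommand{\ubf}{\mathbf{u}}
\newcommand{\vbf}{\mathbf{v}}
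\newcommand{\bla}{\boldsymbol{\lambda}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bet}{\boldsymbol{\eta}}
\newcommand{\bze}{\boldsymbol{\zeta}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\del}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\meas}{meas}

\begin{document}
\title{The expected number of rational points on smooth cyclic covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14G05 (11D45, 11P55)}

\begin{abstract}
Let $f$ be an integral polynomial of large degree $d$ in $n$ variables, with nonsingular leading form. We prove the expected asymptotic formula, with exponent $n-d+d/r$, for the number of $r$-th power values of $f$ in a box, when $r=2$ or $3$ and $n\ge 1.735^d$. Larger $r$ are covered with a somewhat larger base. Earlier results of this strength need $n\gg 2^d$. In this range we obtain the bound for rational points on smooth cyclic covers suggested by Heath-Brown and Pierce. The proof joins the $q$-analogue of van der Corput's method to a study of the restrictions of $f$ to affine subspaces.
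\end{abstract}

\maketitle

\section{Introduction}

Let $f(\x)\in\Z[x_1,\dots,x_n]$ have degree $d$ and a nonsingular leading form $F$, and let $r\ge2$. This paper concerns the integer solutions of
\begin{equation}\label{eqn}
y^r=f(x_1,\dots,x_n)
\end{equation}
with $\x$ in a large box. As in Heath-Brown and Pierce \cite{HBP}, fix a smooth function $w\ge0$, supported in $[-1,1]^n$ and at least $1$ on $[-1/2,1/2]^n$, and put
\[N_{w,B}(f)=\sum_{y\in\Z}\ \sum_{\substack{\x\in\Z^n\\ f(\x)=y^r}}w(\x/B).\]
When $f=F$ and $d=mr$, equation \eqref{eqn} defines a smooth cyclic cover $\phi:X\to\PP^{n-1}$. The number $N_B(\phi)$ of rational points of $X$ whose image has height at most $B$ is then at most $N_{w,2B}(F)$.

Serre \cite[Chapter 13]{Serre} asked whether $N_B(\phi)\ll B^{n-1}(\log B)^c$ for all covers of degree at least $2$. For smooth cyclic covers Munshi \cite{Mun} reached the exponent $n-n/(n+1)$. Heath-Brown and Pierce \cite[Theorem 1]{HBP} then showed, for $d\ge3$ and $n\ge8$, that
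\begin{equation}\label{HBPbound}
N_{w,B}(f)\ll B^{n-3n/(2n+10)}(\log B)^2 .
\end{equation}
More recently Buggenhout, Cluckers, Salberger, Santens and Vermeulen \cite{BCSSV} answered Serre's question for all covers of degree at least $4$.

These estimates save less than $B^{3/2}$ over the trivial bound. A random integer of size $B^d$ is an $r$-th power with probability about $B^{-d+d/r}$, so for large $n$ the correct exponent should be $n-d+d/r$. Accordingly, it is suggested in \cite{HBP} that in favourable cases
\begin{equation}\label{expected}
N_B(\phi)\ll B^{n-m(r-1)}(\log B)^c .
\end{equation}
Birch's theorem \cite{Birch} gives this when $n>(d-1)2^d$. The widest range in the literature is due to Diao and Wurzinger \cite[Theorem 1.3]{DW}. For a nonsingular form they prove an asymptotic formula when
\[n>\Big(1-\frac1{\min\{2^r,r(r+1)\}}\Big)(2^{d+1}-4),\]
and they also allow singular forms and other polynomials in $y$. For double covers their condition reads $n>3\cdot2^{d-1}-3$. The case $(d,r)=(3,2)$ is known for $n\ge6$, by Grimmelt and Sawin \cite{GS}.

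We shall reduce the number of variables by an exponential factor. Put $c_2=c_3=1$ and $c_r=2-2^{2-r}$ for $r\ge4$. Write $\Gamma(x)=(1+x)^{1+x}x^{-x}$, and define $\theta_r\in(0,1)$ and $\ga_r$ by
\[\ga_r=2^{1-\theta_r}=\Gamma(c_r\theta_r).\]
Thus $\theta_2=\theta_3=0.2055\ldots$ and
\[\ga_2=\ga_3=1.7343\ldots,\]
while $0.12<\theta_r<0.21$ and $\ga_r<1.85$ for every $r$.

\begin{thm}\label{main}
Let $r\ge2$ and $\ga>\ga_r$. There is a number $d_0(r,\ga)$ with the following property. If $f\in\Z[x_1,\dots,x_n]$ has degree $d\ge d_0(r,\ga)$ and nonsingular leading form, and if $n\ge\ga^d$, then
\[N_{w,B}(f)=\mathfrak S\mathfrak J\,B^{n-d+d/r}+O_{f,r,w}(B^{n-d+d/r-\del})\]
for some $\del>0$, where $\mathfrak S$ and $\mathfrak J$ are the singular series and integral \eqref{SJ}. Their product is positive if \eqref{eqn} has a nonsingular solution over every $\Z_p$ and $F$ takes a positive value on $\R^n$.
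\end{thm}

Thus in this range the exponent in \eqref{HBPbound} may be replaced by $n-d+d/r$, and by nothing smaller. Taking $f=F$ gives \eqref{expected}, with no logarithm.

\begin{thm}\label{cover}
Let $\phi:X\to\PP^{n-1}$ be the cyclic cover of degree $r$ defined by a nonsingular form of degree $mr$, where $m$ is large enough in terms of $r$. Suppose that $n\ge1.735^{mr}$ if $r\le3$, and that $n\ge 1.85^{mr}$ otherwise. Then
\[N_B(\phi)\ll_\phi B^{n-m(r-1)}.\]
\end{thm}

The number $d_0$ is very large and we have not computed it. We obtain nothing new for small $d$ or for $n<\ga_r^d$. One would like a condition on $n$ that is polynomial in $d$, as Hase-Liu \cite{HL} has found for hypersurfaces over function fields with large constant field. We have not been able to prove this.

We use the circle method. The $q$-analogue of van der Corput's method, brought into this subject by Heath-Brown \cite{HB94}, disposes of the frequencies close to a fraction whose denominator factorizes well. Such approximations were exploited by Heath-Brown \cite{HB10} for cubic Weyl sums and by Diao and Wurzinger \cite{DW} for forms, and the second moment bound \eqref{measE} for the set of remaining frequencies is a variant of one in \cite{DW}. We stop differencing after about $(1-\theta_r)d$ steps, and treat the remaining frequencies in mean square. This needs two further ingredients. The first, in \S\ref{planes}, shows that the restriction of $f$ to a random translate of a fixed subspace is nearly as spread out as a random polynomial. It costs about $\binom{d+k}{k}$ variables to save $B^k$ in this way, and a sparse set of points $\x$ is left over. The second, Lemma \ref{pos}, controls that set by positivity.

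\section{The circle method}

We may assume that $\ga<2$, and we write $c=c_r$ and $\theta=\theta_r$. Fix an integer $s$ so large that $\Gamma(c\theta+1/\log_2(s+1))<\ga$. Put
\[I=\lceil(1-\theta)d\rceil,\qquad k=\lceil c\theta d\rceil+s+30,\qquad k'=\Big\lceil \frac d{\log_2(s+1)}\Big\rceil,\]
\[N=k+k',\qquad D=2(10d+1)^s\binom{d+N}{d}.\]
By Stirling's formula, $D^{1/d}$ tends to a limit less than $\ga$ as $d\to\infty$. So for $d\ge d_0$ we have $k\le d$ and
\begin{equation}\label{size}
n\ge320d^5\max(2^I,2^sD),\qquad dD\le2^d .
\end{equation}

From now on $f$ is fixed and $B$ is large. Implied constants may depend on $f,r,\ga,w$, on a small $\ep>0$, and on other data that do not vary with $B$. A quantity is \emph{negligible} if it is $O(B^{-A})$ for every $A$. A \emph{weight} is a smooth function on $\R^n$, supported in a fixed box, each of whose derivatives is $O(1)$. We write $\EE$ for an average, $|\cdot|$ for the maximum norm, and $\|\cdot\|$ for the distance to the nearest integer. We set
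\[M=B^d,\quad R=B^{d-I},\quad T=\lceil B^{1-1/d}\rceil,\quad H_0=B^{1/(4d^2)},\quad\rho=\frac n{40d^2}.\]
Note that $T^j\ge B^{j-1}$ for $0\le j\le d$, and that $R\le R^c\le B^{k-s-30}$.

Let $Y=C_0M^{1/r}$, with $C_0$ a large constant, and define
\[S(\al)=B^{-n}\sum_{\x\in\Z^n}w(\x/B)e(\al f(\x)),\qquad U(\al)=\sum_{|y|\le Y}e(\al y^r).\]
Then
\begin{equation}\label{circle}
N_{w,B}(f)=B^n\int_0^1S(\al)\overline{U(\al)}\,d\al .
\end{equation}
The major arcs $\Maj$ consist of the $\al\in\R/\Z$ such that $\|q\al\|\le T/M$ for some positive integer $q\le T$. Their measure is $O(B^2/M)$. Let $\mi$ be the complement. The following estimate will be proved in \S\ref{planes}.

\begin{prop}\label{decomp}
We may write $S=S_1+S_2$, where
\[\int_{\mi}|S_1(\al)|^2d\al\ll B^{s+15-k}M^{-1},\]
and where $S_2(\al)=\sum_{|m|\ll M}a(m)e(\al m)$ with $a(m)\ge0$ and $\sum_ma(m)\ll B^{1-k}$.
\end{prop}

\section{The $q$-analogue of van der Corput's method}

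We need to difference derivatives of $f$ as well as $f$ itself. Call a finite family $\F$ of polynomials in $\Z[x_1,\dots,x_n]$, of degrees between $1$ and $d$, \emph{regular} if the following holds for each $j$. Every nontrivial complex linear combination $G$ of the leading forms of the members of degree $j$ satisfies $\dim\{\x:\nabla G(\x)=0\}\le n/2$. For $j=1$ this just means linear independence. The family $\{f\}$ is regular. All our families are independent of $B$.

Let $\Delta_{\vbf}P(\x)=P(\x+\vbf)-P(\x)$. For nonzero scalars $u_1,\dots,u_i$ and a tuple of vectors $\h=(\h_1,\dots,\h_i)$ put
\[\partial_{\ubf,\h}P=(u_1\cdots u_i)^{-1}\Delta_{u_1\h_1}\cdots\Delta_{u_i\h_i}P .\]
This is a polynomial in $\ubf,\h,\x$, with integer coefficients if $P$ has them. Let $\tilde P(\x)=B^{-\deg P}P(B\x)$. The next lemma, proved in \S\ref{last}, supplies the local estimates. In it $\EE_\h$ is the average over $\h\in\Z^{in}$ with $|\h|\le H$.

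\begin{lemma}\label{local}
Let $0\le i<d$ and $H\ge1$. Let $\F$ be a regular family whose members have degree greater than $\max(i,1)$.

{\rm(a)} Suppose that $q$ is prime or that $q\le H$. If $g_1,\dots,g_i$ are positive integers, and no prime divides $q$ and all the integers $a_P$, then
\[\EE_\h\Big|q^{-n}\sum_{\x\bmod q}e\Big(\frac1q\sum_{P\in\F}a_P\,\partial_{\gbf,\h}P(\x)\Big)\Big|\ll\min(q,H)^{-2\rho}.\]

{\rm(b)} If $0<u_1,\dots,u_i\le1$, the $W_\h$ are weights, and the real numbers $\lambda_P$ satisfy $\max|\lambda_P|\gg H$, then
\[\EE_\h\Big|\int W_\h(\x)\,e\Big(\sum_{P\in\F}\lambda_P\,\partial_{\ubf,\h/H}\tilde P(\x)\Big)d\x\Big|\ll H^{-2\rho}.\]
\end{lemma}

We also use a standard consequence of Poisson summation in residue classes and integration by parts. Let $W$ be a weight, $A$ an integral polynomial, and $\Phi$ a real polynomial of degree at most $d$ with coefficients $O(\Lambda)$. Suppose that $\Lambda\ge1$ and $q\Lambda\le B^{1-1/(2d)}$. Then
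\begin{equation}\label{poisson}
B^{-n}\sum_{\x}W(\x/B)\,e\big(A(\x)/q+\Phi(\x/B)+\bze\cdot\x\big)
\end{equation}
is negligible unless $\|q\zeta_l\|\le q\Lambda B^{\ep-1}$ for every $l$. For $\bze=0$ it differs negligibly from
\begin{equation}\label{poisson2}
q^{-n}\sum_{\x\bmod q}e(A(\x)/q)\cdot\int W(\x)e(\Phi(\x))\,d\x .
\end{equation}

Given a weight $W$ and $\bla\in\R^\F$, write
\[S_\F(\bla)=B^{-n}\sum_\x W(\x/B)\,e\Big(\sum_{P\in\F}\lambda_PP(\x)\Big).\]

\begin{prop}\label{vdc}
Let $\F$ be regular, let $1\le i<d$, and let $q=g_1\cdots g_i$ with positive integers $g_l\le T$. Suppose that
\[\lambda_P=a_P/q+\beta_P,\qquad a_P\in\Z,\quad |\beta_P|\le B^{i-\deg P}/q,\]
whenever $\deg P>i$. Taking these $P$ only, let $q^*$ be the least common denominator of the $a_P/q$, and let $\Lambda^*=\max|\beta_P|B^{\deg P}$. If $1\le H\le H_0$ and $\max(q^*,\Lambda^*)\ge H$, then
\[S_\F(\bla)\ll H^{-\rho/2^i}.\]
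\end{prop}

\begin{proof}
We may assume $H>1$. For the moment let $g_1,\dots,g_i$ be any positive integers up to $B/H$. Average over the shifts $g_l\h_l$ with $\h_l\in[1,H]^n$ and apply Cauchy's inequality, for $l=1,\dots,i$ in turn. This gives
\begin{equation}\label{diff}
|S_\F(\bla)|^{2^i}\ll\EE_\h\Big|B^{-n}\sum_\x W_\h(\x/B)\,e\Big(g_1\cdots g_i\sum_{\deg P>i}\lambda_P\,\partial_{\gbf,\h}P(\x)\Big)\Big|
\end{equation}
for certain weights $W_\h$. With $u_l=g_lH/B$, the $\beta_P$ contribute
\[u_1\cdots u_i\sum_P\beta_PB^{\deg P}(\partial_{\ubf,\h/H}\tilde P)(\x/B)\]
to the phase. The largest coefficient in this combination has size $\Lambda=u_1\cdots u_i\Lambda^*$.

Suppose that $\Lambda^*\ge H$. For the given $g_l$ we have $\Lambda\le H^i$. Double one $g_l$ at a time, keeping $g_l\le B/H$, until either $\Lambda\ge H$ or no further doubling is possible. Then $2^{-i}H\le\Lambda\le2H^i$. The rational part of the phase is an integer, since $q\mid g_1\cdots g_i$. By \eqref{poisson2} and Lemma \ref{local}(b), the right side of \eqref{diff} is $O(H^{-2\rho})$.

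Otherwise $\Lambda^*<H\le q^*$. Then $q^*$ has a divisor $q'>H^{1/2}$ which is prime or at most $H$, and in both cases $q'\le T$. Replace the $g_l$ by divisors whose product is $q^*/q'$. The numbers $g_1\cdots g_ia_P/q$ now have least common denominator $q'$, and $\Lambda\le H$. By \eqref{poisson2} and Lemma \ref{local}(a), the right side of \eqref{diff} is $O(H^{-\rho})$.
\end{proof}

\section{Bounding the minor arcs}

In this section we deduce Theorem \ref{main} from Proposition \ref{decomp}. Fix a smooth $\varphi\ge0$, supported in $[-1,1]$, with $\widehat\varphi\ge0$ and $\widehat\varphi(0)=1$. Define
\[\Psi(\al)=T^{-I}\sum_{g_1,\dots,g_I\le T}\ \sum_{a\in\Z}R\,\varphi\big(R(g_1\cdots g_I\al-a)\big)=\sum_{m\in\Z}\Psi_me(\al m).\]
By Poisson summation,
\begin{equation}\label{coeffs}
\Psi_m=T^{-I}\sum_{\substack{h\in\Z,\ g_1,\dots,g_I\le T\\ hg_1\cdots g_I=m}}\widehat\varphi(h/R)\ge0,\qquad\Psi_0=1 .
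\end{equation}
Let $E=\{\al\in\R/\Z:\Psi(\al)=0\}$. For $m\ne0$ the divisor bound gives $\Psi_m\ll T^{-I}|m|^\ep(1+|m|/(RT^I))^{-2}$. Hence
\begin{equation}\label{measE}
\meas E\le\int_0^1|\Psi-1|^2\ll BRT^{-I}\le B^2R^2/M .
\end{equation}

If $\al\in\mi\setminus E$, then Proposition \ref{vdc} applies with $\F=\{f\}$, $i=I$ and $H=H_0$. Indeed $\max(q^*,\Lambda^*)<H_0$ would place $\al$ in $\Maj$. So by \eqref{size},
\begin{equation}\label{cheap}
S(\al)\ll M^{-2}\qquad(\al\in\mi\setminus E).
\end{equation}

The next lemma shows that a nonnegative sequence of small total mass cannot have its Fourier transform concentrated on $E$. It is important that the last term contains $R$, whereas \eqref{measE} alone would give $R^2$.

\begin{lemma}\label{pos}
Let $A(\al)=\sum_{|m|\ll M}a(m)e(\al m)$ with $a(m)\ge0$. Then
\[\int_0^1|A|^2\ll B^2\int_{\al\notin E}|A|^2+B^3RM^{-1}A(0)^2 .\]
\end{lemma}

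\begin{proof}
By \eqref{coeffs},
\begin{equation}\label{lower}
\int_0^1\Psi|A|^2=\sum_{m,m'}\Psi_{m'-m}a(m)a(m')\ge\sum_ma(m)^2=\int_0^1|A|^2 .
\end{equation}
Put $Q=B^I=M/R$. By the divisor bound, $\Psi(\al)$ is $O(B^2R/Q)$ times the number of nonzero points of the lattice $\{(q/Q,R(q\al-a)):q,a\in\Z\}$ in $[-1,1]^2$. The lattice has determinant $R/Q$. If its shortest nonzero vector has length $X_1/Q$, the number of such points is $O(Q/R+Q/X_1)$. Here $X_1\ge1$, and if $X_1\le R$ then $\|q\al\|\le X_1/M$ for some positive $q\le X_1$. Therefore
\begin{equation}\label{upper}
\Psi(\al)\ll B^2\,1_{\al\notin E}+B^2\sum_{X}\frac RX\sum_{q\le X}1_{\|q\al\|\le X/M},
\end{equation}
where $X$ runs over the powers of $2$ in $[1,2R]$.

The Fourier coefficients of $1_{\|q\al\|\le X/M}$ are $O(X/M)$, and vanish off the multiples of $q$. So
\begin{align*}
\sum_{q\le X}\int_{\|q\al\|\le X/M}|A|^2&\ll\frac XM\sum_{q\le X}\ \sum_{m\equiv m'\bmod q}a(m)a(m')\\
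&\ll\frac XM\Big(X\int_0^1|A|^2+B^\ep A(0)^2\Big).
\end{align*}
Insert \eqref{upper} into \eqref{lower}. We obtain the lemma with an extra term $B^2R^2M^{-1}\int_0^1|A|^2$ on the right. This may be absorbed on the left, since $R\le M^{0.21}$.
\end{proof}

Apply the lemma to the sum $S_2$ of Proposition \ref{decomp}. On $\Maj$ we use $|S_2|\ll B^{1-k}$. On $\mi\setminus E$ we have $S_2=-S_1+O(M^{-2})$, by \eqref{cheap}. Since $R\le B^k$, it follows that
\begin{equation}\label{meansq}
\int_\mi|S|^2\ll B^{s+17-k}M^{-1}\le B^{-13}R^{-c}M^{-1}.
\end{equation}
We pair this with a bound for the sum over $y$.

\begin{lemma}\label{Ulem}
We have $\int_E|U|^2\ll B^6R^{c}Y^2/M$.
\end{lemma}

\begin{proof}
Hua's lemma \cite[Lemma 2.5]{Vau} gives $\int_0^1|U|^{2^r}\ll B^\ep Y^{2^r}/M$. With H\"older's inequality and \eqref{measE} this proves the lemma with exponent $2-2^{2-r}$ in place of $c$. It remains to treat $r=3$.

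Let $\al\in E$ and $Z=B^3R^2$. Choose coprime $a,q$ with $1\le q\le M/Z$ and $|q\al-a|\le Z/M$. We claim that $q\le Z$. We have $\sum_{m\ne0}\Psi_me(\al m)=-1$, and the terms of \eqref{coeffs} with $|h|>BR$ contribute negligibly. Group the variables as $u=hg_1\cdots g_{d-I+3}$ and $v=g_{d-I+4}\cdots g_I$. Their ranges
\[U_1=BRT^{d-I+3},\qquad U_2=T^{2I-d-3}\]
are both at least $Z$, because $\theta<0.21$, and $U_1U_2\ge M$. Vinogradov's bilinear estimate \cite[Lemma 13.8]{IK} and the divisor bound give
\[1\ll B^{\ep}T^{-I}U_1U_2\Big(\frac1q+\frac1{U_1}+\frac1{U_2}+\frac q{U_1U_2}\Big)^{1/2}\ll B^{1+\ep}R\Big(\frac1q+\frac1Z\Big)^{1/2},\]
which proves the claim.

Let $S(q,a)=\sum_{y\bmod q}e(ay^3/q)$. By \cite[Theorem 4.1]{Vau} we now have
\[U(\al)\ll q^{-1}|S(q,a)|\,Y(1+M|\al-a/q|)^{-1/3}+B^\ep Z^{1/2}.\]
Moreover $\sum_{q\le Z}\sum_{(a,q)=1}|S(q,a)/q|^4\ll B^\ep$, by \cite[Lemma 4.9]{Vau}. So the fourth moment of the first term over $E$ is $O(B^\ep Y^4/M)$. Cauchy's inequality and \eqref{measE} give $\int_E|U|^2\ll B^6(RY^2+R^4)/M$. Finally $R^3\le M^{0.63}\le Y^2$.
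\end{proof}

From \eqref{cheap}, \eqref{meansq}, Lemma \ref{Ulem} and Cauchy's inequality we conclude that
\[\int_\mi|SU|\ll B^{-3}Y/M .\]

The major arcs are routine. They are the disjoint intervals $\al=a/q+\beta$ with $q\le T$, $(a,q)=1$ and $|\beta|\le T/(qM)$. On them \eqref{poisson2} expresses $S(\al)$ as a normalized complete sum times an integral. By Lemma \ref{local} with $i=0$, these factors are $O(q^{-4})$ and $O((1+M|\beta|)^{-4})$. For small $\del>0$ we may therefore restrict to $q\le B^\del$ and $M|\beta|\le B^\del$, with error $O(B^{-\del}Y/M)$. In this range
\[U(\al)=q^{-1}\sum_{y\bmod q}e(ay^r/q)\int_{-Y}^Ye(\beta y^r)\,dy+O(B^{2\del}),\]
and $\beta f(B\x)=\beta MF(\x)+O(B^{\del-1})$ on the support of $w$. On completing the sum and the integral we find that $\Maj$ contributes $(\mathfrak S\mathfrak J+O(B^{-\del}))M^{1/r-1}$ to the integral in \eqref{circle}, where
\begin{equation}\label{SJ}
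\begin{split}
\mathfrak S&=\sum_{q=1}^\infty q^{-n-1}\sum_{\substack{a\bmod q\\(a,q)=1}}\ \sum_{\x,y\bmod q}e\Big(\frac{a(f(\x)-y^r)}q\Big),\\
\mathfrak J&=\int_\R\int_{\R^n}\int_{-C_0}^{C_0}w(\x)\,e\big(\lambda(F(\x)-y^r)\big)\,dy\,d\x\,d\lambda .
\end{split}
\end{equation}
The series $\mathfrak S$ is an absolutely convergent product of $p$-adic densities. By Hensel's lemma it is positive when there are nonsingular solutions over every $\Z_p$. Also $\mathfrak J=\int \varrho(y^r)\,dy$, where $\varrho$ is the continuous density of the image of $w(\x)d\x$ under $F$. This is positive if $F$ takes a positive value. Theorem \ref{main} follows.

\section{Proof of Proposition \ref{decomp}}\label{planes}

Given $\bxi_1,\dots,\bxi_{N+10d}\in\Z^n$, let $f_{\bnu}(\x)$ be the coefficient of $\tbf^{\bnu}$ in $f(\x+\sum_lt_l\bxi_l)$. We fix these vectors by means of the next lemma, which is proved in \S\ref{last}.

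\begin{lemma}\label{dir}
The $\bxi_l$ can be chosen so that $\deg f_{\bnu}=d-\sum\nu_l$ whenever $\sum\nu_l<d$, and so that any $n/2$ or fewer of these polynomials form a regular family.
\end{lemma}

For $0\le K\le N$ let $\F_K$ be the family of those $f_{\bnu}$ with $\sum\nu_l<d$ and $\nu_l=0$ for $l>K$. Their values at $\x$ determine the polynomial $f(\x+t_1\bxi_1+\dots+t_K\bxi_K)$.

For any family $\F$, let $\F(\x)\in\Z^\F$ be its vector of values and put $V(\F)=\prod_{P\in\F}B^{\deg P}$. For finite $\E\subset\Z^\F$ we shall compare
\[\mu(\E)=B^{-n}\#\{|\x|\le CB:\F(\x)\in\E\}\qquad\text{with}\qquad\sigma(\E)=\#\E/V(\F).\]
Every estimate for $\mu$, whether assumed or proved, is understood to hold for each fixed $C$. Our first aim is the bound
\begin{equation}\label{flat}
\mu(\E)\ll B^{s+11}\sigma(\E)+T^{K-k}\qquad(\E\subset\Z^{\F_K},\ 0\le K\le k).
\end{equation}

Let $q$ be a product of $i$ positive integers, each at most $T$. We partition $\Z^\F$ into \emph{cells of type $(q,i)$}. A cell is obtained by fixing $z_P$ when $\deg P\le i$, and by fixing both $z_P\bmod q$ and $\lfloor z_P/(qN_P)\rfloor$ when $\deg P>i$, where $N_P=B^{\deg P-i}$. It has $\asymp\prod_{\deg P>i} N_P$ elements.

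We begin by showing that a bound for unions of cells implies a bound for all sets. This will be used twice, once with some extra data attached, so we work in the following setting. Let $\G$ be a family and let $\bet_1,\dots,\bet_L\in\Z^n$ be fixed. Let $\G_K$ consist of the coefficients of $\tbf^{\bnu}$ in $P(\x+t_1\bet_1+\dots+t_K\bet_K)$, for $P\in\G$ and $\sum\nu_l<\deg P$. Assume that such a coefficient has degree $\deg P-\sum\nu_l$. Let $\T$ be a nonempty subset of $\{1,\dots,T\}$. Suppose that each $\x$ has a \emph{label} $\om(\x)$ in some abelian group, and that there is a set $\mathcal N$ of size $O(1)$ with
\[\om(\x)-\om(\x+u\bet_l)\in\mathcal N\qquad(\x\ll B,\ u\in\T,\ l\le L).\]
Let $V'\ge1$. For a finite set $\E$ of pairs $(\om,\z)$ with $\z\in\Z^{\G_K}$, put
\[\mu_K(\E)=B^{-n}\#\{|\x|\le CB:(\om(\x),\G_K(\x))\in\E\},\qquad\sigma_K(\E)=\frac{\#\E}{V'V(\G_K)}.\]
A \emph{labelled cell} is the product of one label and one cell.

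\begin{lemma}\label{growth}
Let $b,\kappa$ be fixed positive integers with $V'V(\G_L)\le B^{(b+1)^\kappa}$. Let $X\ge1$ and $\pi_0\ge0$. Suppose that
\[\mu_K(\E)\ll X\sigma_K(\E)+\pi_0\]
whenever $K<L$ and $\E$ is a finite union of labelled cells of one type $(q,i)$, where $1\le i\le b$ and $q$ is a product of $i$ positive differences of elements of $\T$. Then for all $K\le L$ and all finite $\E$,
\[\mu_K(\E)\ll XB^{b+4}\sigma_K(\E)+B^{b+1}\pi_0+(\#\T)^{K+\kappa-L}.\]
\end{lemma}

\begin{proof}
Say that $\E$ has \emph{excess} $x\ge1$ if $\pi=\mu_K(\E)$ is positive and
\[\pi\gg XB^{b+3+x}\sigma_K(\E),\qquad\pi\gg B^{b+1}\pi_0 .\]
Given such a set with $K<L$, we shall find a set $\E'$ at stage $K+1$ for which one of the following holds:
\begin{itemize}
\item[(i)] $\mu_{K+1}(\E')\gg\pi\#\T$ and $\E'$ has excess $x$;
\item[(ii)] $\mu_{K+1}(\E')\gg\pi$ and $\E'$ has excess $(b+1)x$.
\end{itemize}
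Here $C$ is increased by $|\bet_{K+1}|$. This suffices. Indeed, if the first two terms in the conclusion do not bound $\mu_K(\E)$, then $\E$ has excess $1$, and we may iterate up to stage $L$. The ratio $\mu/\sigma$ is always $O(V'V(\G_L))$, so (ii) occurs fewer than $\kappa$ times. Since $\mu_L\ll1$, we obtain $\mu_K(\E)(\#\T)^{L-K-\kappa}\ll1$.

Put $\tau=B^{-2-x}$. Call a labelled cell, of a type allowed in the hypothesis, \emph{dense} if $\E$ contains more than a proportion $\tau$ of it. There are $O(B^b)$ types, so the union of all dense cells has $\mu_K$-measure
\[\ll B^b\big(X\tau^{-1}\sigma_K(\E)+\pi_0\big)\ll\pi/B .\]
Removing it from $\E$ leaves a set $\E^\circ$ with $\mu_K(\E^\circ)\ge\pi/2$. Let $\E^*$ be obtained from $\E^\circ$ by translating the labels by all elements of $\mathcal N$. Then $\#\E^*\ll\#\E$, and $\E^*$ contains a proportion $O(\tau)$ of every labelled cell of an allowed type.

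For $P\in\G_K$ of degree $j$ we have
\[P(\x+u\bet_{K+1})=\sum_{a<j}P_a(\x)u^a+c_Pu^j,\]
where $c_P$ is a constant and the $P_a$ are the members of $\G_{K+1}$. Let $\mathcal B\subset\Z^{\G_{K+1}}$ be a box $z_{P_a}\ll B^{j-a}$ containing all the values that occur. For $\z\in\mathcal B$ define $\z(u)\in\Z^{\G_K}$ by $\z(u)_P=\sum_{a<j}z_{P_a}u^a+c_Pu^j$. Let
\[\nu(\om,\z)=\#\{u\in\T:(\om,\z(u))\in\E^*\},\qquad\E_1=\{\nu\ge1\},\qquad\E_2=\{\nu>b\}.\]
If $\x+u\bet_{K+1}$ is counted by $\mu_K(\E^\circ)$, then $u$ is counted by $\nu(\om(\x),\G_{K+1}(\x))$. Hence
\begin{equation}\label{dich}
b\,\mu_{K+1}(\E_1)+\#\T\,\mu_{K+1}(\E_2)\ge\tfrac12\pi\,\#\T .
\end{equation}

To estimate $\#\E_2$, fix distinct $u_0,\dots,u_b\in\T$, put $u_l=0$ for $l>b$, and write
\[\z(u)_P=\sum_{a\le j}y_{P,a}\prod_{l<a}(u-u_l).\]
The $y_{P,a}$ are integers of size $O(B^{j-a})$, with $y_{P,j}=c_P$. Thus $\z$ is determined by the vectors $\y_a=(y_{P,a})_{\deg P>a}$. We count the pairs $(\om,\z)$ with $(\om,\z(u_i))\in\E^*$ for $0\le i\le b$. There are at most $\#\E^*$ choices for $(\om,\y_0)$. Let $1\le i\le b$, and suppose that $\y_0,\dots,\y_{i-1}$ are known. Then $\z(u_i)$ determines $\y_i$, and lies in one of $O(1)$ cells of type $(q,i)$, where $q=\prod_{l<i}|u_i-u_l|$. This leaves $O(\tau\prod_{\deg P>i}B^{\deg P-i})$ choices for $\y_i$. Count the remaining $\y_a$ trivially, and sum over the $u_i$. We get
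\[\sigma_{K+1}(\E_2)\ll B^{b+1}\tau^b\sigma_K(\E)\le B^{-bx}\sigma_K(\E).\]
The same count with the single point $u_0$ gives $\sigma_{K+1}(\E_1)\ll\#\T\,\sigma_K(\E)$. By \eqref{dich}, either $\E_1$ satisfies (i) or $\E_2$ satisfies (ii).
\end{proof}

We estimate the measure of a cell by Fourier analysis. Fix a Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[-1,1]$ and with $\widehat\psi$ supported in $[-1,1]$. Let $\Cc\subset\Z^\F$ be a cell of type $(q,i)$ and let $\cbf\in\Cc$. For $\deg P>i$ we majorize the condition on $z_P$ by $1_{q\mid z_P-c_P}\psi((z_P-c_P)/(qN_P))$. Take a weight $W\ge0$ with $W\ge1$ on $[-C,C]^n$. Then
\begin{equation}\label{cell}
\mu(\Cc)\le\sum_{\abf\bmod q}\int\prod_{\deg P>i}N_P\widehat\psi(qN_P\beta_P)\cdot S_\F(\bla)e(-\bla\cdot\cbf).
\end{equation}
Here $\lambda_P=a_P/q+\beta_P$ for $\deg P>i$. The integration is over these $\beta_P\in\R$, and over $\lambda_P\in[0,1]$ for $\deg P\le i$.

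Suppose that $\F$ is regular, $\#\F\le D$ and $i\le s$. Then Proposition \ref{vdc} applies throughout \eqref{cell}. By \eqref{size}, the integral of the absolute value over the range $\max(q^*,\Lambda^*)\ge H_0$ is
\begin{equation}\label{tail}
\ll H_0^{-\rho/2^s}\le B^{-dD}\le\sigma(\Cc).
\end{equation}

\begin{lemma}\label{one}
If $\F$ is regular, $f\in\F$ and $\#\F\le D$, then $\mu(\Cc)\ll B\sigma(\Cc)$ for every cell $\Cc$ of type $(q,1)$.
\end{lemma}

\begin{proof}
Consider the part of \eqref{cell} with $H\le\max(q^*,\Lambda^*)<2H$, where $1\le H\le H_0$. Let $\F$ have $D_1$ linear members and $D_2$ others. The $\lambda_P$ with $\deg P>1$ lie in a set of measure $O(H^{2D_2+1}\prod_{\deg P>1}B^{-\deg P})$. By \eqref{poisson}, the sum $S_\F(\bla)$ is negligible unless
\[\Big\|q^*\sum_{\deg P=1}\lambda_P\frac{\partial P}{\partial x_l}\Big\|\ll H^2B^{\ep-1}\qquad(1\le l\le n).\]
The linear forms are independent, so this confines the remaining $\lambda_P$ to a set of measure $O((H^2B^{\ep-1})^{D_1})$. By Proposition \ref{vdc}, this part of \eqref{cell} is $O(B^{\ep D}H^{2D+1-\rho/2}\sigma(\Cc))$. The exponent of $H$ is negative, by \eqref{size}. We sum over powers of $2$ and use \eqref{tail}.
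\end{proof}

For $i>1$, a cell prescribes the exact values of many nonlinear polynomials of different degrees. Birch's treatment of such a system would need $n$ to be quadratic in their number. We avoid this by a first use of Lemma \ref{growth}.

\begin{lemma}\label{levels}
Let $K\le N$ and $1\le i\le s$. If $\E\subset\Z^{\F_K}$ is a finite union of cells of type $(q,i)$, then $\mu(\E)\ll B^7\sigma(\E)+B^{-3d}$.
\end{lemma}

\begin{proof}
Split $\F_K$ into the family $\G$ of members of degree at most $i$ and the family $\A$ of the others. Let $q'\le H_0$ be a positive integer. A \emph{$q'$-atom} is a subset of $\Z^{\F_K}$ obtained by fixing $z_P$ for $P\in\G$, and fixing
\begin{equation}\label{label}
\big(z_P\bmod q',\ \lfloor H_0z_P/B^{\deg P}\rfloor\big)_{P\in\A}.
\end{equation}
We first show that every finite union $\E'$ of $q'$-atoms satisfies
\begin{equation}\label{atoms}
\mu(\E')\ll B^6\sigma(\E')+B^{-4d}.
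\end{equation}

Apply Lemma \ref{growth} to $\G$ with $L=10d$, $\bet_l=\bxi_{N+l}$, $b=1$ and $\kappa=d$. Let $\om(\x)$ be \eqref{label} with $z_P=P(\x)$, and let $V'=(q'H_0)^{\#\A}$. Let $\T$ be the set of multiples of $q'$ in $[1,T]$, so that $\#\T\ge B^{1/2}$. A shift by $u\bet_l$ with $u\in\T$ preserves the residues in \eqref{label}, and changes the integer parts by $O(1)$. For $J\le L$ the family $\A\cup\G_J$ consists of at most $D$ of the $f_{\bnu}$, with distinct indices, and so it is regular. Also $V'V(\G_L)\le B^{dD}\le B^{2^d}$.

It remains to check the hypothesis on cells. Let $q'\mid h\le T$. A labelled cell of type $(h,1)$ corresponds to a subset of $\Z^{\A\cup\G_J}$ whose $\sigma$-measure is comparable with the $\sigma_J$-measure of the labelled cell. Since $q'\mid h$ and $hB^{\deg P-1}\le B^{\deg P}/H_0$, this subset is covered by cells of type $(h,1)$ of comparable total size. So Lemma \ref{one} gives the hypothesis, with $X=B$ and $\pi_0=0$. The conclusion of Lemma \ref{growth} at stage $0$ gives \eqref{atoms}.

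Now return to \eqref{cell}, for a cell $\Cc$ of type $(q,i)$. Let $\chi$ be a fixed smooth function of compact support, equal to $1$ on $[-1,1]$. By \eqref{tail}, with error $O(\sigma(\Cc))$ we may restrict to $q^*\le H_0$ and insert the factor $\prod_{P\in\A}\chi(\beta_PB^{\deg P}/H_0)$. By M\"obius inversion, the restricted sum over the fractions $\abf/q$ is a linear combination, with coefficients $O(B^\ep)$, of complete sums over fractions $\abf/q'$, where $q'\mid q$ and $q'\le H_0$. With $L_P=\max(qN_P,B^{\deg P}/H_0)$ we have
\[\int\widehat\psi(qN_P\beta)\chi(\beta B^{\deg P}/H_0)e(\beta z)\,d\beta\ll L_P^{-1}(1+|z|/L_P)^{-2}.\]
Opening $S_\F$ and carrying out the sums and integrals therefore gives
\[\mu(\Cc)\ll\sigma(\Cc)+B^{\ep-n}\,\#\Cc\sum_{q'}\sum_{\x\ll B}\mathcal K_{q'}(\F_K(\x)-\cbf),\]
where
\[\mathcal K_{q'}(\z)=\prod_{P\in\G}1_{z_P=0}\prod_{P\in\A}1_{q'\mid z_P}\frac{q'}{L_P}\Big(1+\frac{|z_P|}{L_P}\Big)^{-2}.\]
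Average over $\cbf\in\Cc$ and sum over the cells of $\E$. We find that
\[\mu(\E)\ll\sigma(\E)+B^{\ep-n}\sum_{q'}\sum_{\x\ll B}(1_\E*\mathcal K_{q'})(\F_K(\x)).\]
The function $1_\E*\mathcal K_{q'}$ is $O(1)$, its sum is $O(\#\E)$, and it varies by a bounded factor on each $q'$-atom. Replace it by its maximum on each atom, and apply \eqref{atoms} to the superlevel sets. There are $O(B^\ep)$ divisors $q'$ of $q$, so the lemma follows.
\end{proof}

We now apply Lemma \ref{growth} a second time, with $\G=\{f\}$, $L=N$, $\bet_l=\bxi_l$, $\T=\{1,\dots,T\}$, trivial labels and $V'=1$. By \eqref{size} we may take $b=s$ and $\kappa=k'$. By Lemma \ref{levels} we may take $X=B^7$ and $\pi_0=B^{-3d}$. This proves \eqref{flat}.

To pass from \eqref{flat} to exponential sums we use an orthogonality estimate. For $\z\in\Z^{\F_K}$ put $p_\z(\tbf)=\sum_{\bnu}z_{\bnu}\tbf^{\bnu}+F(t_1\bxi_1+\dots+t_K\bxi_K)$, so that $p_{\F_K(\x)}(\tbf)=f(\x+\sum_{l\le K} t_l\bxi_l)$.

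\begin{lemma}\label{orth}
Let $K\le k$. Let $\ell(\z)$ be complex numbers supported on a box $z_P\ll B^{\deg P}$ in $\Z^{\F_K}$, and let $|b_\tbf|\le1$ for $\tbf\in\{1,\dots,T\}^K$. Then
\[\int_\mi\Big|\sum_\z\ell(\z)\,\EE_\tbf\, b_\tbf e(\al p_\z(\tbf))\Big|^2d\al\ll\frac{BV(\F_K)}{T^KM}\sum_\z|\ell(\z)|^2 .\]
\end{lemma}

\begin{proof}
Let $G(m)=\int_\mi g(\al)e(\al m)d\al$, where $\int_\mi|g|^2=1$. By duality it is enough to show that
\[\sum_\z\big|\EE_\tbf\, b_\tbf G(p_\z(\tbf))\big|^2\ll\frac{BV(\F_K)}{T^KM},\]
the sum being over the box. Let $z_0$ be the constant coefficient of $p_\z$ and $z_1,\dots,z_K$ the linear ones. Majorize the conditions on these by $\psi(z_0/M')\prod_l\psi(Tz_l/M')$, where $M'\ge2M$ is a large constant multiple of $M$. Expand the square, with variables $\tbf,\tbf',\al,\al'$. The sum over $z_0,\dots,z_K$ vanishes unless $\|\al-\al'\|\le1/M'$ and $\|\al t_l-\al't_l'\|\le T/M'$ for all $l$. These inequalities imply $\|\al(t_l-t_l')\|\le T/M$, and so $\tbf=\tbf'$, since $\al\in\mi$.

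In the terms with $\tbf=\tbf'$ we sum first over $z_0$, using $\sum_m|G(m)|^2=1$. They contribute $O(T^{-K}(B/T)^KV(\F_K)/M)$, and $(B/T)^K\le B$.
\end{proof}

We can now construct $S_1$ and $S_2$. Take $C=1+\sum_{l\le k}|\bxi_l|$. For $K\le k$, call $\vbf\in\Z^n$ with $|\vbf|\le CB$ \emph{$K$-heavy} if
\[\mu(\{\F_K(\vbf)\})>B^{s+12}/V(\F_K),\]
and \emph{$K$-light} otherwise. Apply \eqref{flat} to the set of values of $\F_K$ at the $K$-heavy points. The first term on the right may be absorbed on the left, so there are $O(B^nT^{K-k})$ such points.

For $|\x|\le B$ and $\tbf\in\{1,\dots,T\}^k$ put $\vbf_K=\x-\sum_{l\le K}t_l\bxi_l$. Insert an average over $\tbf$ into the definition of $S(\al)$. Let $S_2$ be the contribution of the pairs $(\x,\tbf)$ for which $\vbf_K$ is $K$-heavy for all $0\le K\le k$. Its coefficients are nonnegative. Their sum is $O(T^{-k})=O(B^{1-k})$, because $\x=\vbf_0$ is $0$-heavy.

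Classify the other pairs by the largest $K$ for which $\vbf_K$ is $K$-light, and write $S_1=\sum_KS^{(K)}$ accordingly. Membership of class $K$ depends only on $\vbf_K$ and $t_{K+1},\dots,t_k$. Hence
\[S^{(K)}(\al)=B^{-n}\sum_\vbf\varpi(\vbf)\,\EE_{t_1,\dots,t_K}\,w\Big(\frac{\vbf+\sum_{l\le K}t_l\bxi_l}B\Big)e\big(\al p_{\F_K(\vbf)}(\tbf)\big),\]
where $0\le\varpi\le1$ and $\varpi$ is supported on $K$-light points. Moreover $\sum_\vbf\varpi(\vbf)\ll B^nT^{K+1-k}$. This is trivial for $K=k$, and for $K<k$ it holds because $\vbf_{K+1}$ is $(K+1)$-heavy.

Write $w(\x)=\int\widehat w(\bze)e(\bze\cdot\x)d\bze$ to separate $\vbf$ from $\tbf$. For each $\bze$ we obtain a sum as in Lemma \ref{orth}, with
\[\max_\z|\ell(\z)|\le B^{s+12}/V(\F_K),\qquad\sum_\z|\ell(\z)|\ll T^{K+1-k}.\]
That lemma and Minkowski's inequality give
\[\int_\mi|S^{(K)}|^2\ll B^{s+13}T^{1-k}M^{-1}\le B^{s+15-k}M^{-1}.\]
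This establishes Proposition \ref{decomp}.

\section{Proof of Lemmas \ref{local} and \ref{dir}}\label{last}

Both proofs use Birch's device \cite{Birch} of restricting to a diagonal. For Lemma \ref{local} we also need a sublevel set estimate whose exponent is proportional to $n$. We prove it by bounding an interpolation determinant from above and below, in the spirit of Bombieri and Pila \cite{BP}. Let $(\K,\Oc)$ be either $(\Q_p,\Z_p)$, or $\R$ with a fixed bounded interval containing $[-1,1]$. Implied constants in this section do not depend on $p$.

\begin{lemma}\label{sub}
Fix a regular family of forms of degree $j\ge2$, and let $G_{\bla}$ be the linear combination with coefficient vector $\bla$ over $\K$, where $|\bla|=1$. Let $\mathbf E$ be any vector of polynomials over $\K$ of degree less than $j-1$. Then for $\del>0$,
\[\meas\{\x\in\Oc^n:|\nabla G_{\bla}(\x)+\mathbf E(\x)|\le\del\}\ll\del^{n/(6d)}.\]
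\end{lemma}

\begin{proof}
We may assume $\del\le1$. Put $m=\lfloor n/2\rfloor$, $J=j-1$ and $\Delta=2(m+1)J$. Let $L$ be the number of monomials of degree at most $\Delta$ in $\z=(z_1,\dots,z_m)$. Among these monomials each variable has average exponent $2J$.

For each complex $\bla\ne0$, regularity provides integer matrices $A_1,A_2$ such that the $m$ forms $\gbf(\z)=A_1\nabla G_{\bla}(A_2\z)$ have no common zero other than $\z=0$. Then $\C[\z]$ is free over $\C[\gbf]$, with a basis of monomials $\z^\bbf$ of degree at most $m(J-1)$. The products $\z^\bbf\gbf^\abf$ of degree at most $\Delta$ therefore form a basis of the polynomials of degree at most $\Delta$. Their average degree is $2mJ$, so the average of $a_1+\dots+a_m$ is at least $m$.

Keep $A_1,A_2$ and the pairs $(\abf,\bbf)$ fixed. The determinant $\mathcal D(\bla)$ of these products with respect to the monomials is then an integral form in $\bla$. Finitely many such forms have no common zero other than $\bla=0$. By the Nullstellensatz, for every $\K$ and every $\bla$ with $|\bla|=1$, one of them satisfies $|\mathcal D(\bla)|\gg1$. We work with that one.

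Let $\mu>0$ be the measure of the set in the lemma. By Fubini's theorem there is an $\x_0$ such that the set $\Sigma$ of $\z\in\Oc^m$ for which $\x_0+A_2\z$ lies in it has measure $\gg\mu$. The polynomials $\gbf_*=A_1(\nabla G_{\bla}+\mathbf E)(\x_0+A_2\z)$ are $O(\del)$ on $\Sigma$. They differ from $\gbf$ in terms of degree less than $J$, so the products $\z^\bbf\gbf_*^\abf$ again have determinant $\mathcal D(\bla)$. Consequently, for any $L$ points of $\Sigma$, the determinant $\mathcal V$ of the values of the $L$ monomials satisfies $|\mathcal V|\ll\del^{mL}$.

We now choose the points. Pigeonhole dyadically on the measures of fibres, starting with the last coordinate. This gives $\mu_1,\dots,\mu_m$ with $\prod\mu_l\gg\mu^{5/4}$, such that one can reach points of $\Sigma$ by choosing $z_1,\dots,z_m$ in turn, each $z_l$ from a set of measure at least $\mu_l$ that depends on the earlier choices. Each such set contains $\Delta+1$ points at mutual distances $\gg\mu_l$. In this way we obtain points
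\[\z_{\bnu}=\big(\zeta(\nu_1),\zeta(\nu_1,\nu_2),\dots,\zeta(\nu_1,\dots,\nu_m)\big)\in\Sigma\qquad(\nu_1+\dots+\nu_m\le\Delta),\]
where changing $\nu_l$ alone changes $\zeta(\nu_1,\dots,\nu_l)$ by $\gg\mu_l$. The polynomials
\[\prod_{l\le m}\ \prod_{0\le a<\nu_l}\big(z_l-\zeta(\nu_1,\dots,\nu_{l-1},a)\big)\]
are related to the monomials by a unitriangular matrix. The one indexed by $\bnu$ vanishes at $\z_{\bnu'}$ when $\bnu'$ precedes $\bnu$ lexicographically, and has size $\gg\prod\mu_l^{\nu_l}$ at $\z_{\bnu}$. Hence $|\mathcal V|\gg(\prod\mu_l)^{2JL}$. Comparing the two bounds gives $\mu\ll\del^{2m/(5J)}\le\del^{n/(6d)}$.
\end{proof}

We turn to Lemma \ref{local}. Let $\F$ and $i$ be as in that lemma, let $0<|u_l|\le1$, and let $|\bla|=1$. Put $\Phi=\sum\lambda_PP$ in the $p$-adic case and $\Phi=\sum\lambda_P\tilde P$ in the real case. We claim that
\begin{equation}\label{sub2}
\meas\{(\h,\x)\in\Oc^{(i+1)n}:|\nabla_\x\partial_{\ubf,\h}\Phi|\le\del\}\ll\del^{n/(6d^2)}.
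\end{equation}

We may assume $\del<1$. Let $\lambda^{(j)}$ be the largest $|\lambda_P|$ with $\deg P=j$, or $0$ if there is no such $P$. By the pigeonhole principle some $j>\max(i,1)$ has
\[\max(\del,\lambda^{(j+1)},\dots,\lambda^{(d)})\le\del^{1/d}\lambda^{(j)}.\]
On the set in \eqref{sub2}, the members of degree at most $j$ therefore contribute $O(\del^{1/d}\lambda^{(j)})$ to the gradient. Restrict their contribution to a translate of $\{(\z,\dots,\z,a\z):\z\in\Oc^n\}$, where $a$ is an integer. It becomes $\vartheta(a)\nabla G(\z)$ plus terms of lower degree in $\z$. Here $G$ is the combination of the leading forms of degree $j$, and
\[\vartheta(X)=(u_1\cdots u_i)^{-1}\Delta_{u_1}\cdots\Delta_{u_i}X^{j-1}.\]
The $(j-1-i)$-th unit difference of $\vartheta$ is $(j-1)!$, so $|\vartheta(a)|\gg1$ for some $0\le a\le d$. We apply Lemma \ref{sub} on each translate and integrate over the translates. This gives \eqref{sub2}.

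For part (b), write the phase as $\Lambda\,\partial_{\ubf,\h/H}\Phi$ with $\Lambda\gg H$, and take $\del=H^{-1/3}$. Remove the region $|\nabla_\x\partial_{\ubf,\h/H}\Phi|\le\del$ by a smooth cutoff. In the remaining integral each integration by parts saves a factor $\Lambda\del^2\gg H^{1/3}$. The region removed is estimated by its measure. Since $1/H\le\del$, we may replace the average over $\h/H$ by an integral, after multiplying $\del$ by a constant. Then \eqref{sub2} gives the bound $H^{-n/(18d^2)}\le H^{-2\rho}$.

For part (a), suppose first that $q=p$ is prime. We may take $p$ large, so that $\F$ remains regular over $\overline{\mathbb F}_p$. Let $j$ be the largest degree of a member with $p\nmid a_P$, and let $G$ be the corresponding combination of leading forms modulo $p$. The part of the phase of degree $j-i$ in $\x$ is $G_\h=(\h_1\cdot\nabla)\cdots(\h_i\cdot\nabla)G$. The cone $\{(\h,\x):\nabla G_\h(\x)=0\}$ meets the diagonal $\h_1=\dots=\h_i=\x$ in dimension at most $n/2$, so it has codimension at least $n/2$. Hence the $\h$ with $\dim\{\nabla G_\h=0\}>3n/4$ lie on a variety of bounded degree and codimension at least $n/4$. By \cite[Lemma 4]{BHB} they form a proportion $O(\min(p,H)^{-n/4})$ of all $|\h|\le H$.

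For every other $\h$ the normalized sum is $O(p^{-n/8})$. Indeed it vanishes if $j-i=1$. If $j-i\ge2$, Bertini's theorem gives a subspace of $\mathbb F_p^n$, of dimension $n'\ge n/4$, on which $G_\h$ is nonsingular. Deligne's bound \cite[Th\'eor\`eme 8.4]{Del} shows that the sum over each coset is $O(p^{n'/2})$. So for prime $q$ we have the bound $\min(p,H)^{-n/8}$.

If $q=p^t$ with $t\ge2$, split $\x$ into classes modulo $p^{\lceil t/2\rceil}$. The normalized sum is then at most the proportion of $\x$ at which the gradient of the phase polynomial vanishes modulo $p^{\lfloor t/2\rfloor}$. By \eqref{sub2}, its average over $\h$ modulo $q$ is $O(q^{-n/(18d^2)})$. For general $q\le H$, the average $\EE_\h$ is bounded by a constant times the average modulo $q$, which factorizes by the Chinese remainder theorem. It is therefore $O(q^{\ep-n/(18d^2)})=O(q^{-2\rho})$. This proves Lemma \ref{local}.

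Finally we prove Lemma \ref{dir}. Write $N'=N+10d$ and regard the $\bxi_l$ as variables. Let $\mathcal I$ be a set of at most $n/2$ multi-indices with the same sum $i<d$. For $\bla\in\C^{\mathcal I}\setminus\{0\}$, the corresponding combination of the parts of degree $d-i$ of the $f_{\bnu}$ is
\[G=\sum_{\bnu\in\mathcal I}\frac{\lambda_{\bnu}}{\bnu!}\prod_l(\bxi_l\cdot\nabla)^{\nu_l}F .\]
Choose $\cbf\in\C^{N'}$ with $\sum\lambda_{\bnu}\cbf^{\bnu}/\bnu!\ne0$. On the $n$-dimensional subspace where $\bxi_l=c_l\x$ for all $l$, Euler's identity shows that $\nabla_\x G$ is a nonzero multiple of $\nabla F(\x)$. So the cone $\{(\bxi,\x):\nabla_\x G=0\}$ meets this subspace only at the origin, and has dimension at most $N'n$.

Letting $\bla$ vary in projective space, we obtain a variety of dimension less than $N'n+n/2$. Its fibre over a generic $\bxi$ has dimension less than $n/2$. There are finitely many sets $\mathcal I$, and integer points are Zariski dense, so some integral $\bxi$ is generic for all of them. Taking $\#\mathcal I=1$ shows that the degrees are as stated. This proves Lemma \ref{dir}, and the proof of Theorem \ref{main} is complete.

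\end{document}
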